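\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{claim}{Claim}

\newcommand{\bF}{\mathbb F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\del}{\setminus}
\newcommand{\con}{/}

\begin{document}

\sloppy

\title[Frame matroids and lifts of graphic matroids]{Excluded minors for frame matroids and for lifts of graphic matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a matrix is row-equivalent to one with at most two non-zero entries in each column if and only if all of its minors of bounded size are. For each $d$, we prove the same for rank-$d$ lifts of scaled incidence matrices of directed graphs. The bounds do not depend on the field. For abstract matroids the situation is very different: every graphic matroid is a minor of an excluded minor for the frame matroids, and of one for the lifted-graphic matroids. This disproves two conjectures of Chen and Geelen.
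\end{abstract}

\maketitle

\section{Introduction}

Let $\bF$ be a field and let $E$ be a finite set. A {\em space} on $E$ is a subspace $W$ of $\bF^E$. We think of $W$ as the row space of a matrix, and $M(W)$ denotes the matroid of that matrix. For $X\subseteq E$, we obtain $W\del X$ by erasing the coordinates in $X$. We obtain $W\con X$ by doing the same to just those vectors that vanish on $X$. A space of the form $W\con C\del D$ is a {\em minor} of $W$.

A {\em frame} is a family $(f_v: v\in V)$ of vectors in $\bF^E$ such that each element of $E$ lies in the support of at most two of them. A {\em network} is a frame whose vectors sum to zero. A space is a {\em frame space} if it is spanned by a frame, and is {\em graphic} if it is spanned by a network. We let $\gamma(W)$ be the least codimension of a graphic subspace of $W$. Thus $\gamma(W)\le d$ means that, up to column scaling, $W$ is the row space of the incidence matrix of a directed graph with $d$ arbitrary rows appended. In optimization these are the flow problems with $d$ side constraints, while frame spaces are the generalized flow problems.

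Geelen, Gerards, and Whittle~\cite{quasi} introduced quasi-graphic matroids to unify Zaslavsky's frame matroids and lifted-graphic matroids. The proof of their main theorem shows that, if $M(W)$ is $3$-connected and quasi-graphic, then either $\gamma(W)\le 1$ or $W$ is a frame space. Our main results say that each of these two properties is determined by the minors of bounded size, and that this persists for lifts of any fixed rank.

\begin{theorem}\label{lifts}
For each integer $d\ge 0$ there is an integer $n$ such that, over every field, each space $W$ with $\gamma(W)>d$ has a minor $W'$ on at most $n$ elements with $\gamma(W')>d$.
\end{theorem}

\begin{theorem}\label{frames}
There is an integer $n$ such that, over every field, each space that is not a frame space has a minor on at most $n$ elements that is not a frame space.
\end{theorem}

The case $d=0$ of Theorem~\ref{lifts} follows from Tutte's characterization of graphic matroids~\cite{tutte}. Our proofs use compactness and give no explicit value for $n$.

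Binary and ternary matroids are uniquely representable over $\mathrm{GF}(2)$ and $\mathrm{GF}(3)$ respectively, and both classes have finitely many excluded minors; see~\cite{oxley}. The signed-graphic matroids are the matroids of frame spaces over $\mathrm{GF}(3)$. So we obtain the following result, in which $d=1$ gives the even-cycle matroids.

\begin{corollary}
The class of signed-graphic matroids has finitely many excluded minors. For each $d$, so does the class of matroids $M(W)$ with $W$ binary and $\gamma(W)\le d$.
\end{corollary}

Over a fixed finite field, Theorems~\ref{lifts} and~\ref{frames} would follow from the well-quasi-ordering theorem announced in~\cite{rota}. We do not use that theorem, and it fails over infinite fields. Among related results, Funk and Mayhew~\cite{fm} showed that the frame, lifted-graphic, and quasi-graphic matroids have finitely many excluded minors of each rank. DeVos, Funk, Goddyn, and Royle~\cite{dfgr} showed that the bicircular matroids have finitely many excluded minors.

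Without a representation there is no bound on size. Chen and Geelen~\cite{cg}, building on work of Chen and Whittle~\cite{cw}, found infinitely many excluded minors for the lifted-graphic matroids and for the frame matroids. They conjectured that, for each of the two classes, the excluded minors have bounded branch-width~\cite[Conjectures~1.3 and~1.4]{cg}. Both conjectures are false.

\begin{theorem}\label{wild}
Every graphic matroid is a minor of an excluded minor for the class of frame matroids, and is also a minor of an excluded minor for the class of lifted-graphic matroids.
\end{theorem}

Theorem~\ref{wild} is proved in Section~\ref{sec:wild}, which can be read on its own. For the other two theorems we first bound the branch-width of a minor-minimal counterexample, and then bound its size. This is the plan of Thomassen's proof of the excluded-minor theorem for surfaces~\cite{thomassen}. The second step removes the part lying between two nested separations, as is done over finite fields in~\cite{bg,wqo}. Over an infinite field there are infinitely many possible behaviours across a separation, so we replace counting by a descending chain condition.

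We have not been able to combine our two main results.

\begin{conjecture}
For each $d$, the minor-minimal spaces with no frame subspace of codimension at most $d$ have bounded size.
\end{conjecture}

Undefined matroid terms are as in Oxley~\cite{oxley}, and we apply them to a space $W$ by way of $M(W)$. In particular, $r_W(X)=\dim W|X$ and $\lambda_W(X)=r_W(X)+r_W(E-X)-\dim W$. The {\em nullity} of $X$ is $|X|-r_W(X)$. We often identify a subgraph with its edge-set.

\section{Spaces and frames}

We regard $W\con X$ as the subspace of $W$ consisting of the vectors that vanish on $X$. For a subspace $U$ of $W$ we write $[W:U]=\dim W-\dim U$. Then
\begin{equation}\label{codim}
[W:U]=[W|X:U|X]+[W\con X:U\con X].
\end{equation}

Let $(f_v:v\in V)$ be a frame spanning a space $U$. Its {\em graph} $G$ has vertex-set $V$ and edge-set $E$, where $e$ is incident with $v$ when $f_v(e)\neq 0$. An edge is a {\em link}, a {\em half-edge}, or a {\em loose edge} according as it has two, one, or no ends. A network has no half-edges. Paths, forests, blocks, and $2$-connected subgraphs consist of links. An {\em ear} of a subgraph is a path of new edges that meets the subgraph in exactly its two ends.

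For $X\subseteq E$, let $V(X)$ be the set of vertices incident with $X$ and let $G[X]=(V(X),X)$. Loose edges belong to no component. A component of $G[X]$ is {\em balanced} if the restrictions to $X$ of its vectors are linearly dependent. The dependency is then unique up to scaling and has no zero coefficient, and the component has no half-edge. Hence
\begin{equation}\label{rank}
r_U(X)=|V(X)|-b(X),
\end{equation}
where $b(X)$ is the number of balanced components. In a network every component is balanced, and the dependency is the sum.

To obtain a frame spanning $U\con X$, replace the vectors of each balanced component of $G[X]$ by the combination that vanishes on $X$, and discard the vectors of the other components. We denote its graph by $G\con X$. This takes networks to networks. So minors of frame spaces are frame spaces and, by~(\ref{codim}), taking minors does not increase $\gamma$.

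We will use the following facts freely. If $U|X$ is connected and $|X|\ge 2$, then $G[X]$ is connected. Two half-edges and a path joining their ends form a circuit of $U$. So a circuit has at most two half-edges, and has this form if it has two. Finally, suppose that $U\subseteq W$. An edge at a vertex of degree one in $G[X]$ is a coloop of $W|X$, and hence forests of $G$ are independent in $W$.

\begin{lemma}\label{sparse}
Let $G$ be the graph of a frame spanning $U\subseteq W$. Suppose that $W|X$ has no coloops, and that its nullity plus $[W:U]$ is at most $\mu$. Then $W|X$ has at most $3\mu$ series classes. Moreover, $G[X]$ has at most $\mu$ components, at most $\mu$ loose edges, and maximum degree at most $2\mu+2$.
\end{lemma}

\begin{proof}
The space $U|X$ has no coloops and has nullity at most $\mu$. Each component and each loose edge contributes at least one to this nullity. Consider a component that contributes $\mu'$. Its degrees are at least two and, by~(\ref{rank}), its number of half-edges plus $\sum_v(\deg v-2)$ is at most $2\mu'$. So suppressing its degree-two vertices leaves at most $3\mu'$ edges. Two edges at a degree-two vertex are in series in $W|X$.
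\end{proof}

A {\em handle} of a set $B$ in $W$ is a circuit of $W\con B$ that is independent in $W$. If $W|B$ is connected and $D$ is a handle, then $W|(B\cup D)$ is connected. If $W$ is connected and $B\neq\emptyset$, then each $e\notin B$ is in a handle. Indeed, take a circuit $O$ that contains $e$ and meets $B$; then $O-B$ is independent in $W$ and is a union of circuits of $W\con B$.

The next result holds in any matroid. We will apply it when $P$ is a forest that can be removed one leaf at a time.

\begin{lemma}\label{pendant}
Let $S\cup P\subseteq B$ and $D\cap B=\emptyset$. If $S\cup P$ spans $B$ and the elements of $P$ are coloops of $M|(S\cup P\cup D)$, then $(M\con S)|D=(M\con B)|D$.
\end{lemma}

\begin{proof}
Both sides are equal to $(M\con(S\cup P))|D$.
\end{proof}

\section{Sites and reductions}

In this section we identify minors whose frames can be lifted back to the original space. A {\em site} in a space $W$ consists of the following.
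\begin{itemize}
\item A set $Z\subseteq E$ and a separator $Y_0$ of $W\con Z$. We regard $N_0=(W\con Z)|Y_0$ as a subspace of $W$.
\item A frame $(f_u)$ that is a basis of $N_0$ and whose graph $F$, on the edge-set $Y_0$, is connected with no loose edges.
\item A $2$-connected block $J$ of $F$, with distinct vertices $x_1,\ldots,x_t$.
\item Sets $P_1,\ldots,P_t$, called {\em teeth}, where $P_i$ is a path of $F-E(J)$ starting at $x_i$ together with a half-edge at its last vertex.
\end{itemize}
We also require that the union of the teeth with any spanning tree of $J$ is independent in $W$.

A {\em reduction} at this site is a minor $W'=W\con C\del D$ such that $C\cup D\subseteq E(J)$, the set $C$ is a forest, $E(J)-D$ spans $D$ in $W$, and $J'=J\con C\del D$ is a loopless $2$-connected graph in which $x_1,\ldots,x_t$ remain distinct. Since $D$ is coindependent, we may identify $W'$ with the space of vectors in $W$ that vanish on $C$. We write $N_0'=N_0\con C\del D$.

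\begin{lemma}\label{undo}
Let $W'$ be a reduction of $W$ at a site with at least $d+6$ teeth. Let $(g_v)$ be a frame spanning a subspace $U'$ of codimension $d$ in $W'$, and suppose that some subfamily of it spans $N_0'$. Then $W$ has a frame subspace of codimension $d$. If $(g_v)$ is a network, then $W$ has a graphic subspace of codimension $d$.
\end{lemma}

\begin{proof}
Choose a subfamily that is a basis of $N_0'$, and call its members {\em inner}. Let $H$ be its graph and let $A$ be the set of half-edges of $H$. Two teeth and a path of $J'$ joining them form a circuit of $N_0'$, and so contain at most two edges of $A$.

\begin{claim}
At least three teeth meet $A$, and $E(J')\cap A=\emptyset$.
\end{claim}

\begin{proof}[Proof of claim.]
Consider the components of $J'-A$ that contain some $x_i$. For distinct $i,j,k$ there is a path of $J'$ from $x_i$ to $x_k$ through $x_j$. So, if there are at least three such components, then every two are joined by an edge of $A$. Four components would then give a path between two teeth with three edges in $A$. Hence there are at most three, and some tree $T$ of $J'$ contains $x_1,\ldots,x_t$ and has at most two edges in $A$.

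Let $K$ be the union of $T$ and the teeth. As $K$ is independent in $W'$, its rank in $U'$ is at least $|K|-d$. Its rank in $N_0'$ is $|K|-t+1$. So at least $t-1-d\ge 5$ edges of $K$ lie in the supports of vectors that are not inner. These edges are not loops of $N_0'$, so they are in $A$. Thus the teeth contain at least three edges of $A$. Any two teeth contain at most two, so three teeth meet $A$; say $P_1,P_2,P_3$. Each edge of $J'$ is in a circuit with $P_1\cup P_2$, and hence is not in $A$.
\end{proof}

Let $n=|V(J')|$ and let $V^*$ be the set of vertices of $H$ incident with $E(J')$.

\begin{claim}
We have $|V^*|=n$. Exactly one edge of $P_1$ meets $V^*$, and it does so at exactly one end.
\end{claim}

\begin{proof}[Proof of claim.]
Let $I\subseteq\{1,2,3\}$ with $|I|\ge 2$, and let $X_I=E(J')\cup\bigcup_{i\in I}P_i$. From $F$ we see that $N_0'|X_I$ is connected and has rank $n+\sum_{i\in I}(|P_i|-1)$. Since $X_I$ meets $A$, this rank is the number of vertices of $H[X_I]$. So each of the three teeth $P_i$ has exactly $|P_i|-1$ vertices in $H$ that meet no edge of $X_{\{1,2,3\}}-P_i$, and $H[X_{\{1,2,3\}}]$ has $n$ other vertices.

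A circuit formed by two of these teeth and a path of $J'$ is, in $H$, a path with a half-edge at each end. By the vertex count, the two teeth are its end segments. So each of them has just one further vertex, and that vertex meets $E(J')$.
\end{proof}

Each edge of $J'$ has two ends in $V^*$. So every $g_v$ with $v\notin V^*$ vanishes on $E(J')\cup C$, and hence on $E(J)$. We will replace the vectors indexed by $V^*$ with new vectors $(h_u:u\in V(J))$.

For $u\in V(J)$, let $Q_u$ be the edge-set of the component of $F-E(J)$ containing $u$. Let $I_u$ be the span of the vectors $f_x$ at the other vertices of that component, and let $I=\bigoplus_u I_u$. Since $J$ is a block, each $w\in N_0$ is uniquely a sum of vectors $w^u\in\langle f_u\rangle+I_u$. The vector $w^u$ agrees with $w$ on $Q_u$, and the rest of its support consists of edges of $J$ at $u$. Let $N_1$ be the space of vectors in $N_0$ that vanish on $E(J)$. As $\dim N_0'=n+\dim I$, there are exactly $\dim I$ inner vectors outside $V^*$, and they lie in $N_1$.

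First suppose that $J$ is not balanced in $F$. Then $N_1=I$, so the inner vectors outside $V^*$ span $I$. For each $u\in V(J)$, some vector of $N_0'$ has a non-zero coefficient at $f_u$. Hence some combination $\sigma_u$ of $(g_v:v\in V^*)$ does too. Put $h_u=(\sigma_u)^u$.

Now suppose that $J$ is balanced in $F$. Then $N_0'|E(J')$ is connected of rank $n-1$. So a combination $\sigma$ of $(g_v:v\in V^*)$, with no zero coefficient, vanishes on $E(J)$. Together with the inner vectors outside $V^*$, it spans $N_1$. By the second claim, $\sigma$ is non-zero on exactly one edge of $P_1$. If $\sigma\in I$ and $P_1\subseteq Q_u$, then the support of $\sigma^u$ meets a circuit through $P_1\cup P_2$ in exactly one element, which is impossible. So $\sigma\in N_1-I$, and its coefficient at $f_u$ is non-zero for every $u\in V(J)$. Put $h_u=\sigma^u$.

In both cases $h_u$ is non-zero on an edge of $Q_u$ only if one of the removed vectors is, so the new family is a frame. It spans $U'+N_0$, which has dimension $\dim U'+|C|$ and hence has codimension $d$ in $W$. If $(g_v)$ is a network, then $\sum_{v\in V^*}g_v$ vanishes on $E(J')$. So the second case applies and we may take this sum as $\sigma$. Since $\sum_u h_u=\sigma$, the new family is a network.
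\end{proof}

\section{Walls}

An {\em $h$-wall} is a subdivision of the elementary wall of height $h$. We use two known results: a graph of sufficiently large branch-width contains an $h$-wall~\cite{rs}, and the branch-width of the cycle matroid of an $h$-wall tends to infinity with $h$~\cite{hm}.

\begin{lemma}\label{width}
Let $G$ be the graph of a frame spanning $U\subseteq W$, where $[W:U]\le c$.
\begin{itemize}
\item[(a)] If the branch-width of $W$ is large enough in terms of $c$ and $h$, then $G$ contains an $h$-wall.
\item[(b)] If $G-V(X)$ contains a wall that is large enough in terms of $c$ and $w$, then $W\con X$ has branch-width at least $w$.
\end{itemize}
\end{lemma}

\begin{proof}
For each $A\subseteq E$ we have $\lambda_W(A)\le |V(A)\cap V(E-A)|+c$, which gives (a). For (b), let $H$ be the wall. In $(W\con X)|E(H)$ the forests are independent and the rank is at most $|V(H)|+c$. So the connectivity function of this space is at least $\lambda_{M(H)}-c-1$.
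\end{proof}

An {\em $(n,h,t)$-scaffold} is a $2$-connected graph $H$ with a $2$-connected induced subgraph $H_0$, called the {\em backbone}, and a partition of $V(H)-V(H_0)$ into $n$ {\em regions}. We require that no edge of $H$ joins different regions, and that each region contains an $h$-wall that is joined to $H_0$ by $t$ disjoint paths of $H$. Every sufficiently large wall is such a scaffold: take as regions the interiors of $n$ disjoint large subwalls. We can also arrange for the backbone to contain a wall of any given size.

Suppose that $H$ is a scaffold in a graph $G$. A set $S$ of edges {\em touches} the vertices in $V(S)$ and the regions containing them. To {\em absorb} a region is to add to $S$ all edges of $H$ that meet it. We call $S$ {\em closed} if it contains $H_0$ and has absorbed each region that it touches. Closed subgraphs of $H$ are $2$-connected. If a vertex outside $H$ lies in the block of $G$ containing $H$, then it lies on an ear of $H$, and an ear touches at most two regions.

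\begin{lemma}\label{site}
For all $c,h,t$ there exists $w$ with the following property. Let $N$ be a connected space on $Y$ with branch-width at least $w$, and let $U\subseteq N\subseteq N^+$ with $[N^+:U]\le c$. Let $G$ be the graph of a frame spanning $U$, where either the frame is a network or $U=N$. Let $K$ be a set of at most $c$ vertices of $G$. Then there is a set $S\subseteq Y$ such that
\begin{itemize}
\item $N|S$ is connected and $N^+\con S=N\con S$, and
\item $N$ has a site with $Z=S$ and with $t$ teeth, in which $J$ is a subgraph of $G-K$ containing an $h$-wall.
\end{itemize}
\end{lemma}

\begin{proof}
In this proof ``bounded'' means bounded in terms of $c$ alone. Discard any zero vectors. If $U=N$, then $G$ is connected; if it is also balanced, then we rescale the frame to make it a network. Let $\xi(X)$ be $r_N(X)$ minus the size of a maximal forest in $G[X]$. For a network, $\xi(X)=[N|X:U|X]$. Otherwise we only use $\xi$ on connected subgraphs, where it is $0$ or $1$ according as the subgraph is balanced or not. In either case $\xi$ is non-decreasing and takes values between $0$ and $c+1$.

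Let $n$ be large in terms of $c$. By Lemma~\ref{width}, a sufficiently large wall $H$ is an $(n,h,t)$-scaffold in which some component of $N|H_0$ contains a wall $H_1$ of any given size. If $\xi(H_1)<\xi(H)$, then we repeat this inside $H_1$. That happens at most $c+1$ times, so we may assume that $\xi(H_1)=\xi(H)$. A closed subgraph of $H$ is obtained from $H_1$ by adding ears, and each ear is a handle because $\xi$ does not change. So every closed subgraph of $H$ is connected in $N$.

Call a set $S$ {\em good} if it is closed, $N|S$ is connected, $S$ touches a bounded number of regions, and $G[S]$ has a bounded number of components. We start from $S=H_0$ and enlarge it a bounded number of times, keeping it good. The regions that $S$ does not touch are spanned by $H_0$ and a pendant forest, so $\xi(S\cup H)=\xi(S)$.

\begin{claim}
There is a good set $S$ with $\xi(S)=\xi(Y)$.
\end{claim}

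\begin{proof}[Proof of claim.]
Let $S$ be good with $\xi(S)<\xi(Y)$. Choose $B\supseteq S\cup H$ maximal such that $N|B$ is connected and $\xi(B)=\xi(S)$. Let $D$ be a handle of $B$; thus $\xi(B\cup D)>\xi(B)$. All components of $G[B]$ are balanced, and $(N|B)\con S$ has the cycle matroid of the graph $L=G[B]\con S$. Let $\rho$ be the vertex of $L$ arising from the backbone. By Lemma~\ref{sparse}, applied to $D$ in $N\con B$, the set $D$ has a bounded number of components and loose edges in $G\con B$, and touches a bounded number of vertices in the component of $L$ containing $\rho$.

We enlarge $S$ to a set $S'\subseteq B$. First add all blocks of those other components of $L$ that $D$ touches. Next consider each vertex $y$ touched by $D$ in the component containing $\rho$, and the sequence of blocks leading from $\rho$ to $y$. Let $y'$ be the cut vertex at which the sequence leaves the first block, or $y$ if there is only one block. We add all of these blocks, with one exception. If the first block contains an edge of $H$, then in its place we add only a path through $y'$ that is an ear of the image of $H$ in that block, or nothing if $y'$ is in that image. Finally, absorb the regions that are now touched, or are touched by $D$.

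Each vertex of an unabsorbed region lies on a cycle through $\rho$ in the image of $H$. So each $y$ accounts for at most two new regions. Each block of $L$ is a component of $(N|B)\con S$, and is not skew to $S$ since $N|B$ is connected. Each added ear is a handle of the union of $S$ and the absorbed regions. Hence $N|S'$ is connected.

In each component of $L$, the vertices touched by $D$ or by $S'-S$ are connected by $S'-S$. Extend $S'-S$ by a pendant forest to a connected spanning subgraph of each component. Lemma~\ref{pendant} now applies, both in $N$ and in the cycle matroid of $G$. It shows that $D$ is a handle of $S'$ and that $\xi(S'\cup D)=\xi(B\cup D)$. So $S'\cup D$ is a good set with a larger value of $\xi$.
\end{proof}

From now on $\xi(S)=\xi(Y)$. Call the component of $G[S]$ containing $H_0$ the {\em main} component. Let $G_S$ be obtained from $G\con S$ by deleting the vertex, if any, that arises from the main component. The vectors of $G_S$ span $N\con S$. For a network this holds by~(\ref{codim}) and because the vectors sum to zero. Otherwise the main component is not balanced and no vertex is deleted.

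Next we increase $\eta(S)=[N^+|S:N|S]$ until $N^+\con S=N\con S$. If $\eta(S\cup H)>\eta(S)$, then some circuit of $N\con S$ in $H$ is independent in $N^+\con S$. This circuit is connected in $G_S$, so absorbing a single region increases $\eta$. Otherwise some circuit $D$ of $N\con(S\cup H)$ is independent in $N^+\con(S\cup H)$. Let $D'$ be a handle of $S\cup H$ that meets $D$. In $G_{S\cup H}$ each of these circuits is a loose edge, or is connected with at most two half-edges. So each touches at most two regions. After we absorb these regions, both are circuits of $N\con S$, by Lemma~\ref{pendant}. Adding $D\cup D'$ then gives a good set with a larger value of $\eta$.

Let $G_0$ be the block of $G$ containing $H$. Take the vertices of $K$ in $G_0$, and one vertex of $G_0$ from each component of $G[S]$ that meets $G_0$. For each of these outside $H$, add an ear of $H$ through it. Absorb the regions containing the chosen vertices or the ends of the ears. The new edges of an ear form a forest, and each lies in a circuit after the previous set and the absorbed regions are contracted. So $S$ remains good. Now only the main component of $G[S]$ meets $G_0$, and it contains $K\cap V(G_0)$.

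As $n$ is large, some region is untouched. Let $F$ be the component of $G_S$ containing its $h$-wall, and let $J$ be the block of $F$ containing that wall. Then $J$ is a subgraph of $G_0-V(S)$, so it avoids $K$. For each of the $t$ paths from the wall to $H_0$, take as a tooth the part after its last vertex in $J$. Since $F$ has half-edges, its vectors are independent. The teeth and a spanning tree of $J$ form a forest in $G$, so we have a site.
\end{proof}

The following result gives a reduction whose sparse restrictions can be recovered while leaving a large wall unused.

\begin{lemma}\label{reduce}
For all $c,t,\nu,w$ with $t\ge 3$ there exists $h$ with the following property. Let $G$ be the graph of a frame spanning $U\subseteq W$, where $[W:U]\le c$. Consider a site of $W$ with $t$ teeth in which $J$ is a subgraph of $G$ containing an $h$-wall. Then there is a reduction $W'\neq W$ at this site such that
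\begin{itemize}
\item[$(*)$] whenever $W'|X'$ has no coloops and nullity at most $\nu$, there is a set $X''$ such that $W'|X'$ is a minor of $W|X''$ and $W\con X''$ has branch-width at least $w$.
\end{itemize}
\end{lemma}

\begin{proof}
For a connected subgraph $S$ of $J$, let $\xi(S)=r_W(S)-|V(S)|+1$. This is non-decreasing and lies between $0$ and $c+1$. If $S\subseteq S^+$ are $2$-connected and $\xi(S)<\xi(S^+)$, then some ear of $S$ in $S^+$ increases $\xi$. To see this, build $S^+$ from $S$ by adding ears, take the first ear that increases $\xi$, and extend it to $S$ by two disjoint paths in the preceding subgraph.

Take a scaffold $H$ in $J$ with many regions, each containing a large wall. We construct a closed $2$-connected subgraph $S$, starting from the backbone. If $\xi(S\cup H)>\xi(S)$, then absorbing one region increases $\xi$. If $\xi(S)=\xi(S\cup H)<\xi(J)$, then we increase $\xi$ by adding an ear of $S\cup H$ and absorbing at most two regions. We add each of $x_1,\ldots,x_t$ in the same way. Thus we obtain $S$ containing $x_1,\ldots,x_t$, with $\xi(S)=\xi(J)$, and touching at most $2(t+c+1)$ regions.

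Within $S$, choose a subgraph $S_1$ that consists of a cycle and at most $t+c+1$ ears, contains $x_1,\ldots,x_t$, and has $\xi(S_1)=\xi(J)$. Mark $x_1,\ldots,x_t$ and the vertices of degree at least three in $S_1$. From each path of $S_1$ between consecutive marked vertices, put all but one edge into $C$. Extend $C$ by pendant edges, first in $S$ to reach all of $V(S)$, then in $H$ to reach all of $V(H)$, and then in $J$ to reach all of $V(J)$. Let $D=E(J)-(C\cup S_1)$. Since $\xi(S_1)=\xi(J)$, the set $C\cup S_1$ spans $D$. So $W'=W\con C\del D$ is a reduction, and $J'$ has at most $3t+2c+2$ vertices. In particular $W'\neq W$.

Let $X'$ be as in $(*)$. By Lemma~\ref{sparse}, applied to $G\con C$, the number of edges of $X'$ that meet $V(J)$ is bounded in terms of $c$, $t$, and $\nu$. From each of their ends in $J$, take the path in $C$ to $S$; each such path touches at most one region. Let $C'$ be the union of these paths and $C\cap S$, and let $X''=X'\cup C'$. By Lemma~\ref{pendant}, $(W\con C')|X'$ and its subspace $W'|X'$ have the same dimension, so they are equal. Some region is untouched by $X''$, and Lemma~\ref{width}(b) completes the proof.
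\end{proof}

\section{Large branch-width}

\begin{lemma}\label{step}
For all $c,\nu,w$ there exists $w'$ with the following property. Let $U$ be a frame subspace of $W$ with $[W:U]\le c$. Let $X$ be a set such that $W|X$ has no coloops and nullity at most $\nu$, and $W\con X$ has branch-width at least $w'$. Suppose that either $U$ is graphic or $U\con X=W\con X$. Then $W$ has a proper minor $W'$ that satisfies $(*)$ and the following.
\begin{itemize}
\item[(a)] If $\gamma(W')\le\gamma(W|X)\le c$, then $\gamma(W)=\gamma(W|X)$.
\item[(b)] If $W$ and $W|X$ are connected, $W|X$ is not graphic, and $W'$ is a frame space, then $W$ is a frame space.
\end{itemize}
\end{lemma}

\begin{proof}
Let $G$ be the graph of a frame spanning $U$, chosen to be a network if possible. Let $Y$ be a component of $W\con X$ of largest branch-width and let $N=(W\con X)|Y$. For each union $A$ of series classes of $W|X$, let $W_A=W\con(X-A)$. Choose a space $N_A$ with $N\subseteq N_A\subseteq W_A|Y$ and
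$$[N_A:N]=\min(c+1,[W_A|Y:N]).$$
Let $N^+$ be the sum of the spaces $N_A$. Let $K$ be the set of vertices of $G\con X$ that arise from components of $G[X]$. By Lemma~\ref{sparse}, both $[N^+:N]$ and $|K|$ are bounded in terms of $c$ and $\nu$.

Apply Lemma~\ref{site} to $N$ and the graph $(G\con X)[Y]$, with $t=c+6$. We obtain a set $S$ and a site of $N$. This is also a site of $W$, with $Z=X\cup S$, and its block $J$ is a subgraph of $G$. Let $W'$ be the reduction given by Lemma~\ref{reduce}. The contracted forest is independent in $W\con Z$, so $W'|Z=W|Z$.

For (a), let $d=\gamma(W|X)$. Take a network $(g_v)$, with graph $G'$, spanning a subspace $U'$ of codimension at most $d$ in $W'$. By~(\ref{codim}), the codimension is $d$, the space $U'|X$ is a graphic subspace of $W|X$ of maximum dimension, and $U'\con X=W'\con X$.

\begin{claim}
The edge-set $A$ of each component of $G'[X]$ is a union of series classes of $W|X$.
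\end{claim}

\begin{proof}[Proof of claim.]
Restrict all vectors to $X$. Suppose that $s\in W|X$ has support $\{e,f\}$, where $e=uv\in A$ and $f\notin A$. If $f$ is a link, let $x$ be an end of it and scale $s$ so that $s(f)=g_x(f)$. Otherwise let $g_x$ be a new zero vector. Scale the vectors at $V(A)$ by a common factor so that $g_u(e)=s(e)$. Replacing $g_v$ and $g_x$ by $g_v+s$ and $g_x-s$ gives another network. Its vectors at $V(A)$ sum to $s$, so it spans $U'|X+\langle s\rangle$. By maximality $s\in U'|X$. But $A$ is a separator of $U'|X$, so $e$ is a coloop of $U'|X$ and hence of $W|X$, a contradiction.
\end{proof}

Since $(U'\con X)|S=N|S$ is connected, $S$ lies in one component $G^*$ of $G'[Z]$. Any other component is a component of $G'[X]$; let $A$ be its edge-set. The space $U'\con(X-A)$ has codimension at most $d$ in $W'\con(X-A)$. It is spanned by $W'\con X$ and the vectors at $V(A)$, and those vectors vanish on $S$. Hence $[W_A|S:N|S]\le d$. As $N^+\con S=N\con S$, it follows that $[N_A:N]\le d\le c$, and so $N_A=W_A|Y$. Thus, for $v\in V(A)$, the vector $g_v|Y$ belongs to $N^+$ and vanishes on $S$, so it belongs to $N\con S$.

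The same conclusion is clear for a vertex $v$ outside $V(Z)$. So $g_v|Y_0\in N_0'\subseteq U'$ for every vertex $v$ outside $G^*$. Split each such $g_v$ into two vectors, namely $g_v|Y_0$ and the remainder. This gives another network spanning $U'$. A vector of $N_0'$ is a combination of the $g_v$ whose coefficients are constant on $G^*$, and we may take that constant to be zero. So the vectors $g_v|Y_0$ just produced span $N_0'$, and (a) follows from Lemma~\ref{undo}.

For (b), since $W$ is connected we have $N_X\neq N$. So $S$ is not skew to $X$, and $W|Z$ is connected. Let $(g_v)$ be a frame spanning $W'$, with graph $G'$. Then $G'[Z]$ is connected, and it is not balanced because $W|X$ is not graphic. So the vectors outside $V(Z)$ span $W'\con Z$. Split these vectors as above and apply Lemma~\ref{undo} with $d=0$.
\end{proof}

A {\em $d$-obstruction} is a minor-minimal space with $\gamma>d$. A {\em frame obstruction} is a minor-minimal space that is not a frame space.

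Suppose that all $i$-obstructions have at most $\nu$ elements and that $\gamma(W)>i$. Then $W$ has an $i$-obstruction $W\con C\del D$ with $C$ independent, and $W\del D$ has nullity at most $\nu$. Deleting coloops does not change $\gamma$. So there is a set $X$ such that $\gamma(W|X)>i$ and $W|X$ has no coloops and nullity at most $\nu$. We call such a set an {\em $i$-witness}.

\begin{lemma}\label{bounded}
If Theorem~\ref{lifts} holds for all integers less than $d$, then the $d$-obstructions have bounded branch-width. If it holds for $d=0$, then the frame obstructions have bounded branch-width.
\end{lemma}

\begin{proof}
Let $W$ be a $d$-obstruction of very large branch-width. For any element $e$, the space $W\con e$ has codimension at most one in $W$. So $W$ has a graphic subspace $U$ of codimension $c=d+1$. We construct sets $X_0=\emptyset,X_1,\ldots,X_d$ such that each $W\con X_i$ has large branch-width and $X_i$ is an $(i-1)$-witness for $i>0$. The required widths are chosen in reverse order, using Lemma~\ref{step}.

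Given $X_i$, let $W'$ be the minor from Lemma~\ref{step}. By (a), we have $\gamma(W')>\gamma(W|X_i)\ge i$. For $i=d$ this contradicts the minimality of $W$. For $i<d$, apply $(*)$ to an $i$-witness in $W'$, and let $X_{i+1}$ be an $i$-witness contained in the resulting set $X''$. Then $W\con X_{i+1}$ has $W\con X''$ as a minor, as required.

Now let $W$ be a frame obstruction of very large branch-width. Then $W$ is connected. A $0$-witness has bounded nullity and hence bounded branch-width, so it omits some element $e$. Thus $W\del e$ is a frame space that is not graphic. Apply Lemma~\ref{step} to $W\del e$, with $U=W\del e$ and $X=\emptyset$. As above, we obtain a $0$-witness $X$ such that $W\con X$ has large branch-width. Taking $X$ minimal makes $W|X$ connected. For $f\in X$, the space $U=W\con f$ is a frame subspace of codimension one with $U\con X=W\con X$. Now Lemma~\ref{step}(b) shows that $W$ is a frame space, a contradiction.
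\end{proof}

\section{Bounded branch-width}

Given a frame and a partition $(A,B)$ of $E$, we call the vertices in $V(A)\cap V(B)$ {\em terminals}.

\begin{lemma}\label{terminals}
Every frame space $U$ is spanned by a frame with at most $6\lambda_U(A)$ terminals. If $U$ is graphic, then this frame can be taken to be a network.
\end{lemma}

\begin{proof}
Choose a frame, or a network, $(f_v)$ spanning $U$ with the least number $s$ of terminals. A {\em piece} is a balanced component of $G[A]$ or of $G[B]$, and its {\em degree} is its number of terminals. If there are $p$ pieces then, by~(\ref{rank}), $s=\lambda_U(A)+p-b(E)$.

No terminal $x$ has $f_x|A\in U$, since otherwise we could split $f_x$ into $f_x|A$ and $f_x|B$. So no piece has degree one. Suppose that a piece of $G[A]$ and a piece of $G[B]$ both have degree two, with terminals $\{x,z\}$ and $\{z,y\}$ respectively.

If $x\neq y$, scale the vectors so that both dependencies are sums; in a network they already are. Let $q$ be the sum of the vectors at the vertices of the two pieces other than $x$ and $y$. Then $q=-(f_x|A+f_y|B)$. Negate these vectors, and add $q$ to each of $f_x$ and $f_y$. The result is a frame with the same span, the same sum, and fewer terminals, a contradiction.

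So $x=y$ and the two pieces form a component of $G$. This component is balanced, since otherwise $U$ contains $f_x|A+\alpha f_x|B$ for some $\alpha\neq 1$, and hence contains $f_x|A$.

Give weight $\frac12$ to each piece in such a pair, and weight $1$ to every other piece of positive degree. The total weight is at least $p-b(E)$. Let each piece share its weight equally among its terminals. A terminal receives at most $\frac12+\frac13$, so $s\le\lambda_U(A)+\frac56 s$.
\end{proof}

We will use Tutte's Linking Theorem~\cite[Section~8.5]{oxley}: if $A$ and $B$ are disjoint sets in a matroid $M$, and $k$ is the minimum of $\lambda_M(X)$ over $A\subseteq X\subseteq E(M)-B$, then $M$ has a minor $M'$ on $A\cup B$ with $\lambda_{M'}(A)=k$.

\begin{lemma}\label{size}
For all $d$ and $w$ there is a bound, independent of the field, on the size of the $d$-obstructions and the frame obstructions of branch-width at most $w$.
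\end{lemma}

\begin{proof}
Suppose that $W_1,W_2,\ldots$ are obstructions of one kind, with branch-width at most $w$ and with sizes tending to infinity. In the frame case we put $d=0$, and we may assume that the fields are infinite. Indeed, the determinant of a family of vectors with prescribed sets containing their supports is multilinear, so extending the field does not affect whether a space is a frame space.

By passing to a subsequence, we can make any countable collection of finitely-valued parameters eventually constant, and we do this whenever needed. We write $W$ for a term that is late enough for the finitely many sets under discussion.

\smallskip
\noindent{\em A chain of separations.}
Root a branch-decomposition of each $W_s$ and descend it, always choosing a child with at least half of the leaves. Label the elements by positive integers so that the sets met are initial segments. For each $a$, every late enough term has an initial segment of size between $a$ and $2a$ with $\lambda\le w$. We may assume that $\lambda(X)$ is eventually constant for each finite set $X$. Let $k$ be least such that every finite set lies in a finite set with $\lambda\le k$. Then there are finite sets $A_1\subsetneq A_2\subsetneq\cdots$ with $\lambda(A_i)=k$, such that every finite superset of $A_1$ has $\lambda\ge k$. Put $B_i=E-A_i$.

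By Tutte's Linking Theorem, there is a partition $(C_i,D_i)$ of $A_{i+1}-A_i$ with $\lambda_{W\con C_i\del D_i}(A_i)=k$. We take $C_i$ independent, $D_i$ coindependent, and both the same for all late terms. For $m\le n$, let $C=\bigcup_{m\le i<n}C_i$ and $D=\bigcup_{m\le i<n}D_i$, and put $W[m,n]=W\con C\del D$. This is a space on $A_m\cup B_n$.

We have $\lambda(A_i)=[W|A_i:W\con B_i]$. Removing elements of $B_i$ can only shrink the first of these spaces and enlarge the second. So neither changes when we contract $C_i$ and delete $D_i$. Applying this for $i=n-1,\ldots,m$ shows that
$$W[m,n]|A_m=W|A_m\quad\mbox{and}\quad W[m,n]\con B_n=W\con B_m.$$
Thus $\lambda_{W[m,n]}(A_m)=k$, and so $W[m,n]|B_n=W|B_n$ and $W[m,n]\con A_m=W\con A_n$. It also follows that $C$ is independent and $D$ is coindependent, so $\dim W[m,n]=\dim W-|C|$.

Let $Q_n$ be the quotient of the vector space $W|A_n$ by $W\con B_n$; it has dimension $k$. Each class in $Q_n$ has a representative vanishing on $C$, and restricting such representatives to $A_m$ gives an isomorphism from $Q_n$ to $Q_m$. These isomorphisms are compatible, so we identify all of the quotients with one space $Q$. Write $\beta(x)\in Q$ for the class of $x\in W|A_n$. Each $y\in W|B_n$ then has a class $\beta(y)\in Q$ such that, for all $m\le n$ and $x\in W|A_m$,
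\begin{equation}\label{glue}
(x,y)\in W[m,n]\quad\mbox{if and only if}\quad\beta(x)=\beta(y).
\end{equation}

\smallskip
\noindent{\em Records.}
For each $j$, the proper minor $W[j,j+1]$ has a network spanning a subspace of codimension at most $d$ or, in the frame case, a spanning frame. By Lemma~\ref{terminals}, we may choose it with at most $6(k+d)$ terminals, which we label. For $m\le j$, reduce it to a frame in $W[m,j+1]$ by contracting and deleting the intermediate elements. A merged vertex inherits the labels of its constituents, and we still call the labelled vertices terminals. For a vertex $v$ of the reduced frame, let $\delta_v$ be the set of elements of $A_m$ that were incident with a constituent of $v$. An element lying in two of the sets $\delta_v$ is a link of the reduced frame.

The {\em record} $K^m_j$ consists of the sets $\delta_v$ and their labels, omitting unlabelled empty sets. For networks it also lists the codimension of the reduced span, and the sets of terminals whose vectors, restricted to $A_m$, have classes summing to zero. There are finitely many possible records for each $m$, so we may assume that $K_j^m$ is the same for all late terms. By K\H{o}nig's Lemma there are records $K^1,K^2,\ldots$ such that, for each $m$, infinitely many $j$ have $K^i_j=K^i$ for all $i\le m$.

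The number of terminals and the recorded codimension are bounded and non-decreasing along this sequence, so they are constant from some index $m_0$ on. Let $T$ be the common set of terminals. Consider $m_0\le m\le n$, and view $K^n$ as a graph. In reducing $K^n$ to $K^m$ no terminal is discarded and no two are merged. For networks, $C$ is a forest of $K^n$, by~(\ref{codim}), and the listed sets of terminals are the same in $K^m$ and $K^n$. For frames, $C$ is independent in the span, so the components of $C$ that survive the reduction are trees.

Choose $m_0<m_1<\cdots$ so that the records for $j=m_{a+1}-1$ agree with $K^1,\ldots,K^{m_a}$. From now on $m$ and $n$ range over these indices. A family $(f_v)$ {\em fits} $K^n$ if each $f_v\in W|A_n$ has its support in $\delta_v$, and $\beta(f_v)=0$ for $v\notin T$. The frame that gave the record $K^n$ provides one such family, which we call $(g_v)$.

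When $m$ and $n$ are consecutive indices, the frame that gave the record $K^m$ lies in $W[m,n]$. Let $(y_v)$ be its restriction to $B_n$, with graph $L$. By~(\ref{glue}), any family that fits $K^n$ and has $\beta(f_v)=\beta(y_v)$ for all $v\in T$ can be glued to $(y_v)$ along $T$, giving a frame in $W$.

\smallskip
\noindent{\em The network case.}
Let $\cB^n$ be the set of tuples $(\beta(f_v):v\in T)$, taken over the families that fit $K^n$ and sum to zero. This is a subspace of $Q^T$. Summing vectors over the trees of $C$ shows that $\cB^n\subseteq\cB^m$ for $m\le n$. So $\cB^m=\cB^n$ for two consecutive indices among the first $k|T|+2$. Hence some family $(f_v)$ fits $K^n$, sums to zero, and can be glued to $(y_v)$.

Let $K_0$ be the spanning subgraph of $K^n$ formed by the links on which this family is non-zero. For each component $R$ of $K_0$ we have $\sum_{v\in R}f_v=0$. So $R\cap T$ is listed in $K^m$, and hence in $K^n$. Therefore $h_R=\sum_{v\in R}g_v$ has class zero and belongs to $W$. The vectors $h_R$ form a network supported on links outside $K_0$, with graph $K^n\con K_0$. Together with the glued family they form a network in $W$. Writing $r$ for the rank of a graph, the dimension of its span is
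$$r(K_0\cup L)+r(K^n\con K_0)\ge r(K^n\cup L)\ge r(K^m\cup L)+|C|\ge\dim W-d.$$
This contradicts $\gamma(W)>d$.

\smallskip
\noindent{\em The frame case.}
Let $t=|T|$. A {\em demand} consists of a tuple $(\beta_v)\in Q^T$ and vectors $\phi^1,\ldots,\phi^t\in\bF^T$ with $\sum_v\phi^i_v\beta_v=0$ for each $i$. Let $\cB^n$ be the set of demands for which some family $(f_v)$ fits $K^n$, has $\beta(f_v)=\beta_v$ for $v\in T$, and is such that
$$\textstyle\{f_v:v\notin T\}\cup\{\sum_{v\in T}\phi_v^if_v:1\le i\le t\}\quad\mbox{spans}\quad W\con B_n.$$
For $v\in T$, let $Q_v^n$ be the space of classes of the vectors in $W|A_n$ with support in $\delta_v$.

We first show that $\cB^n\subseteq\cB^m$ for $m\le n$. Given a family as above, add $\varepsilon g_v$ to $f_v$ for each $v\notin T$. For all but finitely many $\varepsilon$ the spanning condition still holds, these vectors are non-zero on all of their links, and the vectors of each discarded component of $C$ are independent on $C$. On each tree of $C$, take the combination that vanishes on $C$, with coefficient one at the terminal if there is one. Restricting these combinations to $A_m$ gives a family that fits $K^m$ and has the same classes at $T$. It meets the spanning condition, since the vectors in $W\con B_m$ vanish on $C$. The same construction shows that $Q_v^n\subseteq Q_v^m$.

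The spaces $Q_v^n$ change at most $kt$ times. Consider a run of indices on which they are constant, and let $\Omega$ be the set of demands with $\beta_v\in Q_v^n$ for all $v\in T$. The vector at a terminal can be written as $f_v=s_v(\beta_v)+z_v$, where $s_v$ is a fixed linear map and $z_v$ has class zero and support in $\delta_v$. Fix the $z_v$ and the vectors outside $T$. The spanning condition then says that one of certain determinants is non-zero, and these are polynomials of degree at most $2t$ in the demand. So $\Omega-\cB^n$ is the common zero set, in $\Omega$, of a family of polynomials of degree at most $2t$ in at most $kt+t^2$ variables. Whenever this set grows, the space of all such polynomials that vanish on it shrinks. Hence $\cB^m=\cB^n$ for two consecutive indices, among an initial segment whose length depends only on $k$ and $t$.

For these indices, put $\beta_v=\beta(y_v)$. Let $\phi^1,\ldots,\phi^t$ span the space of those $\phi\in\bF^T$ for which $\sum_{v\in T}\phi_vy_v$ is a combination of the vectors $y_v$ with $v\notin T$. This is a demand, and it is in $\cB^m$ because the frame with record $K^m$ spans $W[m,n]$. So it is in $\cB^n$. Glue a corresponding family to $(y_v)$. The span of the resulting frame restricts onto $W|B_n$ and contains $W\con B_n$. So $W$ is a frame space, a contradiction.
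\end{proof}

\begin{proof}[Proof of Theorems~\ref{lifts} and~\ref{frames}.]
Theorem~\ref{lifts} follows from Lemmas~\ref{bounded} and~\ref{size} by induction on $d$. The same two lemmas then give Theorem~\ref{frames}.
\end{proof}

\section{Abstract matroids}
\label{sec:wild}

It remains to prove Theorem~\ref{wild}. Two ingredients come from Chen and Geelen~\cite{cg}: altering two complementary bases, and recovering a graph from its four-element cocircuits. We show that they can be combined with graphs that have arbitrarily large minors.

Let $m\ge 2$, and let $V_1,\ldots,V_4$ be disjoint sets of size $m+1$. Each $V_i$ has a distinguished vertex $a_i$, called a {\em corner}; the other vertices are {\em ordinary}. For $i\in\{1,3\}$ and $j\in\{2,4\}$, take a path $R_{ij}$ from $a_i$ to $a_j$ that has vertex-set $V_i\cup V_j$ and alternates between the two sets. The ordinary vertices of $V_i$ are ordered by each of the two paths through them. We require only that the first in either order is the last in the other.

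Let $H$ be the union of the four paths. It is a simple graph with $4m+4$ vertices and $8m+4$ edges. The corners have degree two and are pairwise non-adjacent, and the ordinary vertices have degree four. The edges are partitioned into the two bonds $P=R_{12}\cup R_{34}$ and $Q=R_{14}\cup R_{32}$.

\begin{lemma}\label{cuts}
If a non-trivial edge-cut of $H$ has at most four edges, then one of its sides is a single vertex, a pair of corners, or a corner and one of its neighbours.
\end{lemma}

\begin{proof}
First suppose that the cut misses one of the four paths. By symmetry, one side $S$ lies in $V_3\cup V_4$. Each ordinary vertex of $S$ sends two edges to $V_1\cup V_2$ and each corner sends one. So $S\neq V_3\cup V_4$, and the cut also meets $R_{34}$. The result follows by counting.

Otherwise the cut meets each path exactly once. So one side $S$ contains $a_1$ and $a_3$ and meets every path in an initial segment. If $S$ contains an ordinary vertex of $V_i$, then it contains the first in one order, and hence all of them. It then contains an ordinary vertex in each adjacent class. Thus $S=\{a_1,a_3\}$ or $S=V(H)-\{a_2,a_4\}$.
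\end{proof}

In particular, $H$ stays connected when we delete one vertex or two corners. A bond has {\em type $0$} if all four corners lie on one side. For each of the three pairings $\pi$ of the corners, a bond has {\em type $\pi$} if it separates the two pairs. The bonds $Q$ and $P$ have types $12|34$ and $14|23$, and the bond with side $(V_1\cup V_2\cup\{a_3\})-\{a_2\}$ has type $13|24$.

We call a set $\cS$ of bonds {\em admissible} if it is obtained as follows. Take all bonds of type $0$ and, for each pairing $\pi$, all or none of the bonds of type $\pi$. Then add or remove each of $P$ and $Q$ at will.

\begin{lemma}\label{quotient}
If $\cS$ is admissible, then the forests of $H$ that are disjoint from some bond outside $\cS$ are the independent sets of a matroid $M(\cS)$ of rank $4m+2$. Its cocircuits of size at most four are the sets $\delta_H(v)$, for ordinary $v$, and the sets $\delta_H(a_i)\cup\delta_H(a_j)$, for $i\neq j$.
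\end{lemma}

\begin{proof}
We check that the complements of the bonds in $\cS$ form a linear subclass of hyperplanes of $M(H)$. Consider a partition of $V(H)$ into three connected sets whose cuts are all bonds. If the corners are distributed as $(4,0,0)$, then all three bonds are in $\cS$. For $(3,1,0)$ and $(2,1,1)$ at most one is. For $(2,2,0)$, one bond has type $0$ and the other two have a common type. Neither of those two is $P$ or $Q$, since each side of $P$ and of $Q$ induces a path between its two corners. So both or neither are in $\cS$.

By Crapo's theorem~\cite[Section~7.2]{oxley}, this linear subclass determines a single-element extension of $M(H)$. Contracting the new element gives $M(\cS)$. The hyperplanes of $M(\cS)$ are the members of the subclass, and the colines of $M(H)$ that lie in no member. The description of the small cocircuits now follows from Lemma~\ref{cuts}.
\end{proof}

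\begin{lemma}\label{criterion}
Let $\cS$ be admissible. Then $M(\cS)$ is a frame matroid if and only if, for some pairing $\pi$, no bond of type $\pi$ is in $\cS$. It is lifted-graphic if and only if, for some pairing $\pi$, every bond of type $\pi$ is in $\cS$.
\end{lemma}

\begin{proof}
Let $M=M(\cS)$, and let $G_\pi$ be obtained from $H$ by identifying each of the two pairs in $\pi$. This graph is connected, it has $r(M)$ vertices, and each vertex star is a cocircuit of $M$. So it is a framework for $M$ in the sense of~\cite[Lemma~3.7]{quasi}. By~\cite[Lemmas~5.4 and~6.4]{quasi}, $G_\pi$ represents $M$ as a frame matroid if and only if no two disjoint cycles form a circuit. It represents $M$ as a lifted-graphic matroid if and only if every two disjoint cycles form a dependent set.

Cycles of $H$ are dependent in $M$. So the only disjoint cycles of $G_\pi$ that matter are the {\em $\pi$-linkages}, which consist of two disjoint paths of $H$ joining the pairs in $\pi$. Each of the two paths is independent, since it avoids the star of some corner. A bond disjoint from a $\pi$-linkage has type $0$ or $\pi$. Each $\pi$-linkage is disjoint from some bond of type $\pi$, and each bond of type $\pi$ is disjoint from some $\pi$-linkage. Hence all $\pi$-linkages are independent exactly when $\cS$ has no bond of type $\pi$, and all are dependent exactly when $\cS$ has every such bond.

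It now suffices to show that any graph $G$ representing $M$, in either sense, is one of the graphs $G_\pi$. We may assume that $G$ is connected. Then $|V(G)|\ge r(M)=|E(M)|/2$, and each vertex star contains a cocircuit. By Lemma~\ref{quotient}, $G$ is loopless and each of its stars is a four-element cocircuit. The stars are distinct, since $G$ is connected and has more than two vertices.

An edge of $H$ joining two ordinary vertices lies in only two such cocircuits, and every ordinary vertex has an ordinary neighbour. So $\delta_H(v)$ is a star of $G$ for each ordinary $v$. The remaining two stars partition the edges at the corners, and therefore $G=G_\pi$ for some $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{wild}.]
Let $\cS_F$ consist of $P$, $Q$, and all bonds of types $0$ and $13|24$. Let $\cS_L$ consist of all bonds of types $0$, $12|34$, and $14|23$, except for $P$ and $Q$. By Lemma~\ref{criterion}, $M(\cS_F)$ is not a frame matroid, but removing either $P$ or $Q$ from $\cS_F$ gives a frame matroid. Likewise $M(\cS_L)$ is not lifted-graphic, but adding either $P$ or $Q$ to $\cS_L$ gives a lifted-graphic matroid.

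The forest $P$ is the complement of the bond $Q$, and each proper subset of $P$ avoids a bond that separates one corner from the other three. So changing whether $Q\in\cS$ changes only whether the single set $P$ is independent. It therefore preserves $M(\cS)\del e$ for $e\in P$ and $M(\cS)\con e$ for $e\in Q$. Symmetrically, changing whether $P\in\cS$ preserves the remaining single-element deletions and contractions. Thus $M(\cS_F)$ and $M(\cS_L)$ are excluded minors for their respective classes.

Let $H'$ be the subgraph induced by the ordinary vertices. Both matroids have $M(H')$ as a restriction. Take $m=k^2+2$, and call the $k^2$ ordinary vertices of each class that are neither first nor last {\em free}. Split each of $R_{12}\cap H'$ and $R_{34}\cap H'$ into $k$ subpaths, each containing $k$ free vertices of $V_2\cup V_3$. We may order the free vertices along $R_{32}$ as we please, so we can make an edge of $R_{32}$ join each subpath of the first kind to each subpath of the second. Then $H'$ has a $K_{k,k}$-minor, and every graph is a minor of $K_{k,k}$ for some $k$.
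\end{proof}

\end{document}
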